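# Semialgebraic volumes and oscillatory integrals to high precision in singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a bounded semialgebraic set in $\mathbb R^n$ defined by $s$ polynomials of degree $D$ with $\tau$-bit coefficients. We compute its volume to $p$ bits, deterministically and unconditionally, in $(sD)^{O(n)}\tau^{O(1)}p\log^3p$ bit operations. We also evaluate oscillatory integrals with arbitrary polynomial phase over such sets, at a cost polylogarithmic in the frequency and the inverse error. This gives wavenumber-robust ReLU approximation through arbitrary caustics. The main step is a bound on the numerical conditioning of Picard–Fuchs systems, proved with the Hodge metric.

## 1. Introduction

Let $f_1,\dots,f_s,P,Q\in\mathbb Z[x_1,\dots,x_n]$ have degree at most $D\ge2$ and coefficients of at most $\tau$ bits. Let $X$ be the subset of the ball $|x|\le2^\tau$ defined by a Boolean formula in the signs of the $f_j$. Every bounded set defined by such data lies in a ball of radius $2^{\tau(sD)^{O(n)}}$ [2], so our results cover all bounded sets. Costs are bit operations, to which one adds $(sD)^{O(n)}$ evaluations of the formula. Throughout, $p\ge2$.

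Basic problems of real algebraic geometry, such as emptiness and sampling, can be solved in time $(sD)^{O(n)}\tau^{O(1)}$ [1]. We ask whether the volume can be computed within the same bound, with polynomial dependence on the number $p$ of correct bits.

### Previous results

The guarantees for sampling and moment methods [14, 17] are exponential in $p$.

The best general result is due to Lairez, Mezzarobba and Safey El Din [18], who use Picard–Fuchs equations. For each *fixed* set, their running time is essentially linear in $p$. As a function of the set, they bound the *arithmetic* cost of the *algebraic* subroutines, assuming a conjecture of Dimca. This leaves open how the cost of the numerical integration depends on the input.

A Picard–Fuchs equation can be found in singly exponential arithmetic time [4]. Ramesh and Weiss [20] recently reduced the number of such equations needed for convex bodies defined by concave polynomials. To my knowledge, no bound jointly polynomial in $s,D,\tau,p$ was known for general sets, even in an arbitrary fixed dimension.

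For oscillatory integrals, frequency-robust methods exist in one variable [9, 10, 16]. In several variables, the recent work [23] computes asymptotic series from the Gauss–Manin system and notes that the superasymptotic approximation loses accuracy near caustics.

### New results

**Theorem 1.** A deterministic algorithm computes $\int_XQ\,dx$ with absolute error at most $2^{-p}$ in
$$(sD)^{O(n)}\,\tau^{O(1)}\,p\log^3p$$
bit operations.

**Theorem 2.** Let $\kappa$ be a rational number whose numerator and denominator have at most $\tau$ bits. A deterministic algorithm computes $\int_XQ\,e^{i\kappa P}dx$ with absolute error at most $2^{-p}$ in
$$(sD)^{O(n)}(\tau p)^{O(1)}$$
bit operations.

The implied constants are absolute. Nothing is assumed about the singularities of $X$ or the stationary points of $P$. Polynomial dependence on $n$ is not expected, since volume computation is #P-hard already for polytopes [22]. The exponents are not optimized, and no claim of practical efficiency is made.

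**Corollary 3.** Fix a semialgebraic set $X\subset[-1,1]^n$ defined over $\mathbb Q$. Fix functions $a,\phi$ that are real analytic near $[-1,1]^{l+n}$, with $\phi$ real valued. For $K\ge2$ and $0<\varepsilon<1/2$, the function
$$u(\xi,\kappa)=\int_Xa(\xi,x)e^{i\kappa\phi(\xi,x)}dx$$
is approximated within $\varepsilon$, uniformly on $[-1,1]^l\times[0,K]$, by a ReLU network with bounded weights and at most $C\log^c(K/\varepsilon)$ neurons. The constants do not depend on $K$ or $\varepsilon$.

### The idea

Henríquez and Schwab [13] approximate high-frequency scattering densities by networks whose depth is polylogarithmic in the wavenumber. Their idea is to confine the large parameter to univariate profiles, split these into transition and regular zones, and cross many scales by repeated doubling. Their profiles come from the Melrose–Taylor expansion, which requires a smooth convex obstacle.

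Theorem 2 and Corollary 3 take up their goal of polylogarithmic cost where no such expansion is available, and Section 6 likewise isolates the oscillation in one variable. Our profiles are one-parameter integrals of rational functions. Their transition zones surround the singular points of a Picard–Fuchs system, and we cross the scales by dyadic steps. The danger is that a single step could lose exponentially many digits, as happens for general Fuchsian equations with large coefficients. Theorem 5 shows that this does not happen here.

### Standard tools

Determinants and adjugates over $\mathbb Z[t]$, and approximations to the complex roots of integer polynomials, can be computed in polynomial time. We also use binary splitting [6], with the integer multiplication of [12].

**(BS)** Consider $N\ge2$ matrices of dimension $S^{O(1)}$. Suppose their entries are Gaussian integers of $S^{O(1)}\log N$ bits, or polynomials with such coefficients truncated at degree $S^{O(1)}$. A balanced product tree computes their product exactly in $S^{O(1)}N\log^3N$ bit operations.

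## 2. The Picard–Fuchs system

Let $\nu,m\ge4$, and let $F$ be a form of degree $m$ in $x_1,\dots,x_\nu$ defining a smooth hypersurface $Y\subset\mathbb P^{\nu-1}$. Put
$$\Omega=\sum_i(-1)^{i-1}x_i\,dx_1\cdots\widehat{dx_i}\cdots dx_\nu .$$
For a form $A$ of degree $km-\nu$, let $[A]_k$ be the class of $A\Omega/F^k$ in $H=H^{\nu-1}(\mathbb P^{\nu-1}\setminus Y,\mathbb C)$.

The residue identifies $H$ with the primitive middle cohomology of $Y$. Up to sign, it is $(2\pi i)^{-1}$ times integration over the circle fibres of the boundary of a tubular neighbourhood of $Y$. Write $\langle\cdot,\cdot\rangle$ for the cup product on $H$, which is nondegenerate.

Let $\mathcal R=\mathbb C[x]/(\partial_1F,\dots,\partial_\nu F)$ and $m^*=\nu(m-2)+1$. We use the following classical facts; for the first two see [11; 21, Ch. 6].

**(G1)** Smoothness of $Y$ is equivalent to $\mathcal R_{m^*}=0$. In that case each $\dim\mathcal R_j$ depends only on $m,\nu,j$, and $\dim\mathcal R=(m-1)^\nu$.

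**(G2)** The filtration of $H$ by the pole order $k$ is the Hodge filtration, and its $k$-th graded piece is $\mathcal R_{km-\nu}$. For $k\ge2$,
$$\Big[\sum G_i\partial_iF\Big]_k=\frac1{k-1}\Big[\sum\partial_iG_i\Big]_{k-1}.$$

**(G3)** (Carlson–Griffiths [5].) If $k+k'<\nu$, then $\langle[A]_k,[B]_{k'}\rangle=0$. If $k+k'=\nu$, then
$$\langle[A]_k,[B]_{k'}\rangle=\pm\frac{(2\pi i)^{\nu-2}\,m}{(k-1)!\,(k'-1)!}\operatorname{Res}_0\frac{AB\,dx}{\partial_1F\cdots\partial_\nu F}.$$
Here $\operatorname{Res}_0$ is the Grothendieck residue, and the sign depends only on $k,k'$.

Now let $F_t,A_t\in\mathbb Z[t][x]$ be forms in $x$ of degrees $m$ and $km-\nu$, where $1\le k\le\nu$. Assume that $F_1$ is smooth. Let $S\ge m^\nu$ bound their degrees in $t$ and the bit lengths of their coefficients. There are at most $S^2$ monomials of degree at most $\nu m$. Write $\nabla$ for the Gauss–Manin derivative in $t$.

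**Lemma 4.** In $S^{O(1)}$ bit operations one can compute:

- monomials $b_1,\dots,b_\mu$ of degrees $k_jm-\nu$, with $\mu\le S$ and $k_j<\nu$;
- a polynomial $\Delta\in\mathbb Z[t]$ with $\Delta(1)\ne0$;
- $\Lambda\in\mathbb Z[t]^{\mu\times\mu}$, $a\in\mathbb Z[t]^\mu$ and $c_{ij}\in\mathbb Z[t][x]$.

All degrees and bit lengths are $S^{O(1)}$. Off the zero set $\Sigma$ of $\Delta$, the form $F_t$ is smooth, the classes $\omega_j=[b_j]_{k_j}$ form a basis of $H_t$, and
$$\Delta x_i^{m^*}=\sum_jc_{ij}\partial_jF_t,\qquad\Delta\nabla\omega=\Lambda\omega,\qquad\Delta[A_t]_k=a\cdot\omega.\tag{1}$$

*Proof.* Consider the degrees $m^*$ and $lm-\nu$ for $1\le l\le\nu$. In each degree, choose products $x^\alpha\partial_jF_1$ forming a basis of that part of the Jacobian ideal. Complete them by monomials to a basis of all forms of that degree. These monomials are the $b_j$. None occurs in degree $m^*$ or $\nu m-\nu$.

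Replace $F_1$ by $F_t$ in these bases. Their matrices have determinants in $\mathbb Z[t]$ that are nonzero at $t=1$. Let $\Delta$ be $\nu!$ times the product of these determinants. Off $\Sigma$, (G1) and (G2) show that $F_t$ is smooth and that $\omega$ is a basis.

Inverting the matrix in degree $m^*$ gives the $c_{ij}$. Inverting the other matrices and applying (G2) reduces any class of pole order at most $\nu$ to the basis, using each inverse at most once. Apply this to $[A_t]_k$ and to $\nabla\omega_j=-k_j[b_j\partial_tF_t]_{k_j+1}$. This involves $O(\nu)$ inverses and products of matrices of size $S^{O(1)}$. ∎

The local solutions of
$$\Delta y'=\Lambda y\tag{2}$$
are exactly the vectors $y_j=\gamma(\omega_j)$, where $\gamma$ is a flat linear functional on $H_t$. Integration over a fixed cycle is such a functional. Let $T(t,t_0)$ be the fundamental matrix of (2) with $T(t_0,t_0)=\mathrm{Id}$.

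## 3. The system is well conditioned

**Theorem 5.** Let $L\ge1$, $|t_0|\le2^L$ and $2^{-L}\le r\le2^L$. If $\operatorname{dist}(t_0,\Sigma)\ge2r$, then
$$\|T(t,t_0)\|\le\exp(S^{O(1)}L)\qquad\text{for }|t-t_0|\le r.$$

*Proof.* Write $E$ for any bound of the form $\exp(S^{O(1)}L)$. A product of $S^{O(1)}$ such bounds is again one.

Fix $t$ with $|t-t_0|\le r$. A nonzero integer polynomial of degree $S^{O(1)}$ whose zeros all lie in $\Sigma$ has modulus at least $1/E$ at $t$. Indeed, its leading coefficient has modulus at least $1$, and each linear factor has modulus at least $2^{-L}$. In particular $1/E\le|\Delta(t)|\le E$.

Give $Y=Y_t$ the Fubini–Study metric, so that its volume is $m\pi^{\nu-2}/(\nu-2)!$. The Hodge norm $\|v\|$ of $v\in H_t$ is the $L^2$ norm of its harmonic representative. It is therefore at most the $L^2$ norm of any smooth representative, and $|\langle v,v'\rangle|\le\|v\|\|v'\|$.

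We show that the basis $\omega$ is well conditioned in this norm, and that the norm of a flat section varies slowly.

*Step 1: $\|\omega_j\|\le E$.* Write $F=F_t$ and $\partial F=(\partial_1F,\dots,\partial_\nu F)$. On the unit sphere of $\mathbb C^\nu$, some coordinate has modulus at least $\nu^{-1/2}$. The first identity in (1) therefore gives $|\partial F|\ge1/E$ there. The vector field
$$\xi(x)=\overline{\partial F(x)}\big/|\partial F(x)|^2$$
and its first derivatives are bounded by $E$ on the sphere, and $dF(\xi)=1$.

By Taylor's formula there is $\epsilon\in[1/E,1]$ such that $\epsilon|\xi|\le1/2$ and
$$|F(x+w\xi(x))-w|\le|w|/2\qquad\text{if }|x|=1,\ F(x)=0,\ |w|\le\epsilon.\tag{3}$$
For $|\lambda|=1$ we have $\xi(\lambda x)=\lambda^{1-m}\xi(x)$. Hence the map $\psi(x,w)=[x+w\xi(x)]$, with $|w|=\epsilon$, is invariant under $(x,w)\mapsto(\lambda x,\lambda^mw)$. It descends to a map from a circle bundle over $Y$ to $\mathbb P^{\nu-1}\setminus Y$.

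By (3), decreasing $\epsilon$ deforms $\psi$ within this complement to the boundary of a tubular neighbourhood. So the residue of $\omega_j$ is represented by $\pm(2\pi i)^{-1}$ times the fibre integral of $\psi^*(b_j\Omega/F^{k_j})$.

Evaluate this form on horizontal lifts of unit tangent vectors of $Y$. We have $|x+w\xi|\le2$ and $|F(x+w\xi)|\ge\epsilon/2$, and the differential of $x+w\xi$ is bounded by $E$. The representative therefore has pointwise norm at most $E$, which gives $\|\omega_j\|\le E$.

*Step 2: a determinant bound.* Let $\Pi=(\langle\omega_i,\omega_j\rangle)$, ordered by pole order. By (G3) it is block anti-triangular. The blocks with $k_i+k_j=\nu$ are square by Hodge symmetry, and $\det\Pi$ is, up to sign, the product of their determinants.

By (1) and the transformation law for residues,
$$\operatorname{Res}_0\frac{b_ib_j\,dx}{\partial_1F\cdots\partial_\nu F}=\Delta^{-\nu}\cdot\Big(\text{coefficient of }(x_1\cdots x_\nu)^{m^*-1}\text{ in }b_ib_j\det c\Big).$$
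Hence
$$\det\Pi=\left(\frac{(2\pi i)^{\nu-2}}{(\nu-2)!\,\Delta(t)^\nu}\right)^{\mu}R(t),$$
where $R\in\mathbb Z[t]$ has degree $S^{O(1)}$. The cup product is nondegenerate, so $R$ has no zero outside $\Sigma$. Thus $|\det\Pi|\ge1/E$.

Let $V$ express $\omega$ in a Hodge-orthonormal basis. In that basis the cup product has operator norm at most $1$, so $|\det V|^2\ge|\det\Pi|\ge1/E$. Step 1 gives $\|V\|\le E$. Therefore
$$\|V^{-1}\|\le\|V\|^{\mu-1}/|\det V|\le E.$$
Every functional $\gamma$ on $H_t$, with the dual Hodge norm, thus satisfies
$$E^{-1}\|\gamma\|\le\big|(\gamma(\omega_j))_j\big|\le E\|\gamma\|.\tag{4}$$

*Step 3: flat transport.* The spaces $H_t$ form a polarized variation of Hodge structure of rank $\mu$. Its flat connection is the sum of a connection preserving the Hodge metric and $\theta+\theta^*$, where $\theta$ is the Higgs field.

We use the Griffiths–Schmid–Simpson estimate, in the explicit form given by Sabbah and Schnell [7, "Basic estimate"]. For any such variation on $0<|u|<1$,
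$$\|\theta_{\partial/\partial u}\|\le\frac{C_0}{|u|\,\big|\log|u|\big|},\qquad C_0=\frac12\binom{\mu+1}{3}^{1/2}.$$
Apply this to the disc of centre $t-r/4$ and radius $r/2$. This disc avoids $\Sigma$, and $t$ corresponds to $u=1/2$. We get $\|\theta_{\partial/\partial t}\|\le6C_0/r$.

Along the segment from $t_0$ to $t$, the norm of a flat section therefore changes by a factor of at most $e^{12C_0}$ in either direction. The same then holds for flat functionals. Combining this with (4) at $t_0$ and at $t$ proves the theorem. ∎

**Dyadic subdivision.** Take a segment of length greater than $2^{-L}$ in $|t|\le2^L$, with Gaussian rational endpoints. Approximate $\Sigma$ within $2^{-L}$. Bisect a piece of length $\ell$ whenever $\ell>2^{-L}$ and its distance to the approximate roots is less than $9\ell$.

There are $O(L)$ levels, and $O(\deg\Delta)$ pieces are bisected at each. The final pieces are of two kinds.

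- *Residual* pieces have length at most $2^{-L}$. There are $O(\deg\Delta)$ of them, all within $O(2^{-L})$ of $\Sigma$.
- *Good* pieces have length $\ell>2^{-L}$ and distance at least $8\ell$ from $\Sigma$.

If $t_0$ is an endpoint of a good piece, Theorem 5 gives
$$\|T(t,t_0)\|\le\exp(S^{O(1)}L)\qquad\text{for }|t-t_0|\le2\ell.\tag{5}$$

## 4. Rational integrals with nonnegative denominator

Let $\mathbb S$ be the unit sphere of $\mathbb R^\nu$, with surface measure $d\sigma$. Put $\Phi=\sum_ix_i^m$.

**Theorem 6.** Let $\nu,m\ge4$ be even and let $1\le k\le\nu$. Let $F\ne0$ and $A$ be integer forms of degrees $m$ and $km-\nu$, with $F\ge0$ on $\mathbb R^\nu$. Suppose that a given $S\ge m^\nu$ bounds the bit lengths of their coefficients, and that $\int_{\mathbb S}|A|F^{-k}d\sigma\le2^S$. Then
$$I=\int_{\mathbb S}AF^{-k}d\sigma$$
can be computed within $2^{-p}$ in $S^{O(1)}p\log^3p$ bit operations.

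*Proof.* Apply Lemma 4 to $F_t=(1-t)F+t\Phi$ and $A_t=A$. For $0<\operatorname{Re}t\le1$ we have $\operatorname{Re}F_t>0$ on $\mathbb S$. So $\mathbb S$ defines a cycle in the complement of $Y_t$, and $\Omega$ restricts to $d\sigma$ on it. In this strip,
$$y_j(t)=\int_{\mathbb S}b_jF_t^{-k_j}d\sigma$$
solves (2), and
$$g(t):=\int_{\mathbb S}AF_t^{-k}d\sigma=a(t)\cdot y(t)/\Delta(t).$$
The function $g$ is holomorphic in the open strip.

For $0<\operatorname{Re}t\le1/2$ we have $|F_t|\ge F/2$, so $|g(t)|\le B:=2^{S+k}$. By dominated convergence, $g(t)\to I$ as $t\downarrow0$.

We compute $y(1)$, continue $y$ to a small $r>0$, and then extract the limit. The working precision is $p+S^{O(1)}$ bits.

*Step 1: initial values.* If $b_j=x^\alpha$, integrating $x^\alpha e^{-\Phi}$ in polar coordinates gives
$$y_j(1)=\frac m{(k_j-1)!}\prod_i\int_{\mathbb R}u^{\alpha_i}e^{-u^m}du.$$
These numbers are at most $2^{S^{O(1)}}$.

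Truncating a factor to $|u|\le U$ causes an error of at most $2^{S^{O(1)}}e^{-U^m/2}$. So we may take $U$ rational, of $O(\log(Sp))$ bits, with $U^m=O(p)+S^{O(1)}$. Integrating the exponential series termwise gives a hypergeometric series, of which $O(p)+S^{O(1)}$ terms suffice. It is summed within the stated cost by (BS).

*Step 2: continuation.* Let $r=2^{-S^{O(1)}}\le1/4$ be a power of two such that $1$ and $r$ are both at distance at least $r$ from $\Sigma$. Every sufficiently small such $r$ has this property, by Cauchy's lower bound for the nonzero roots of $\Delta(t)$ and $\Delta(1+t)$. We fix $r$ in Step 3.

Put $J=2\deg\Delta+1$, and consider the broken lines
$$1\to\tfrac12+ij/J\to r,\qquad1\le j\le J.$$
At each common endpoint, their directions differ by at least a constant times $1/J$. So for a small absolute constant $c>0$, each root of $\Delta$ is within $cr/J$ of at most two of the lines. Some line therefore stays at distance $cr/J$ from $\Sigma$. Root approximation finds one that stays at least half that far away.

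Subdivide its two segments, with $L=S^{O(1)}$ so large that no piece is residual. This gives $S^{O(1)}$ good pieces.

On a piece $[t_0,t_0+h]$, write $T(t_0+h,t_0)=\sum_jT_jh^j$. By (5) and Cauchy's estimate,
$$\|T_jh^j\|\le2^{S^{O(1)}-j}.$$
Thus $p+S^{O(1)}$ terms suffice. By (2), the terms satisfy a recurrence of order $S^{O(1)}$ whose coefficients are affine in $j$, with leading coefficient $(j+1)\Delta(t_0)$. After clearing denominators, (BS) computes the partial sum.

Finally, multiply these $S^{O(1)}$ transition matrices. Each has norm at most $2^{S^{O(1)}}$, so only $S^{O(1)}$ bits are lost. This computes $y(r)$ within the stated cost.

*Step 3: the limit at zero.* If $a=0$, then $I=0$. Otherwise put $\vartheta=t\,d/dt$. Use (1) to find the linear relation of least order over $\mathbb Q(t)$ among the classes $(t\nabla)^i[A]_k$, $0\le i\le\mu$. This is linear algebra on data of size $S^{O(1)}$. It yields
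$$\sum_{j=0}^dt^jq_j(\vartheta)\,g=0,\qquad q_j\in\mathbb Z[\vartheta],\quad q_0\ne0,$$
with $d$ and all bit lengths $S^{O(1)}$. The Gauss–Manin connection has regular singularities [8]. By Fuchs' criterion, $\deg q_j\le\deg q_0=:o\le\mu$.

For $\operatorname{Re}z>0$, define
$$M(z)=\int_0^r(t/r)^zg(t)\,\frac{dt}t.$$
Then $|M(z)|\le B/\operatorname{Re}z$, and $zM(z)\to I$ as $z\downarrow0$. Each $\vartheta^ig$ is bounded on $(0,r]$, by Cauchy's estimate on discs of radius $t/2$. Integration by parts gives
$$\sum_{j=0}^dr^jq_j(-z-j)\,M(z+j)=\beta(z),\tag{6}$$
where
$$\beta(z)=-\sum_jr^j\left(\frac{q_j(\vartheta)-q_j(-z-j)}{\vartheta+z+j}\,g\right)(r)=\sum_{i<o}\beta_i(z)\,(\vartheta^ig)(r).$$
The $\beta_i\in\mathbb Q[z]$ are explicit and have degree less than $o$.

There are $\eta=2^{-S^{O(1)}}\le1/2$ and $C=2^{S^{O(1)}}$, independent of $p$ and of $r\le1$, with the following property. For every integer $l\ge0$, the polynomial $q_0(-z-l)$ has no zero in $0<|z|\le\eta$, and
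$$\sum_j|q_j(-z-l-j)|+\sum_i|\beta_i(z+l)|\le C\,|q_0(-z-l)|\qquad\text{for }|z|=\eta.\tag{7}$$

To see this, note that the left side is at most $2^{S^{O(1)}}(l+1)^o$. Let $W=2^{S^{O(1)}}$ bound the roots of $q_0$. For $l\ge2W+2$, each linear factor of $q_0(-z-l)$ has modulus at least $(l+1)/2$. For smaller $l$, the polynomial $q_0(-z-l)$ is nonzero with integer coefficients of size $2^{S^{O(1)}}$. Its lowest nonzero term then dominates on $|z|\le\eta$, and its modulus on $|z|=\eta$ is at least $\eta^o/2$. This proves the property.

Now fix $r$ as in Step 2, with $r\le1/(2C)$. Equation (6) continues $M$ meromorphically to $\operatorname{Re}z>-1$. Its only possible pole in $|z|\le\eta$ is at $0$. Since $zM(z)\to I$, that pole is at most simple and has residue $I$.

For $N\ge2$, set $M_l=0$ for $l\ge N$. Define rational functions $M_{N-1},\dots,M_0$ by
$$\sum_jr^jq_j(-z-l-j)\,M_{l+j}(z)=\beta(z+l).\tag{8}$$
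We claim that on $|z|=\eta$,
$$|M(z+l)-M_l(z)|\le B\,2^{l-N}\qquad(l\ge0).$$
For $l\ge N$, this follows from $|M(z+l)|\le B$. For $l<N$, subtract (8) from the shifted equation (6) and use downward induction. By (7), the error is at most $2rC\cdot B2^{l-N}\le B2^{l-N}$. This proves the claim, and integrating over the circle gives
$$|I-\operatorname{Res}_{z=0}M_0|\le B2^{-N}.$$
Take $N=p+S^{O(1)}$.

By linearity, $\operatorname{Res}_{z=0}M_0=\sum_iu_i(\vartheta^ig)(r)$, where $u_i\in\mathbb Q$ is the residue obtained from (8) with $\beta_i$ in place of $\beta$. By (7) and $rC\le1/2$, that solution is bounded by $2C$ on the circle. Hence $|u_i|\le2C$.

The solution is a quotient of polynomials. Its numerator is an entry of a product of $N$ matrices over $\mathbb Z[z]$. Its denominator is an integer times $\prod_{l<N}q_0(-z-l)$. This product vanishes at $0$ to order at most $o$, because different $l$ involve different roots of $q_0$. So it suffices to compute modulo $z^{2o+1}$, and (BS) gives the $u_i$ within the stated cost.

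Finally, each $(\vartheta^ig)(r)$ is a linear combination of the $y_j(r)$, with computable rational coefficients of $S^{O(1)}$ bits. Step 2 supplies these values. ∎

## 5. Proof of Theorem 1

If $n$ is odd, replace $X$ by $X\times[0,1]$. After rescaling, we may assume that $n$ is even and that $X$ lies in the unit ball $\mathbb B$. This adds at most two defining polynomials and increases $\tau$ polynomially. Discard any zero $f_j$.

**Reduction to one polynomial.** We use the linear algebra of Ben-Or, Kozen and Reif [3]. The set $\mathcal Z$ of realizable strict sign vectors of the $f_j$ has size $(sD)^{O(n)}$. It can be listed in $(sD)^{O(n)}\tau^{O(1)}$ bit operations [1, Ch. 13].

The functions $\zeta\mapsto\prod_{j\in I}\zeta_j$ span $\mathbb Q^{\mathcal Z}$. Select a basis from them one coordinate at a time: adjoin the products of the current basis with the next coordinate, then discard dependent elements. Solving a linear system gives
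$$1_X=\sum_Ic_I\operatorname{sign}\prod_{j\in I}f_j\qquad\text{almost everywhere on }\mathbb B.$$
There are at most $|\mathcal Z|$ terms, and the $c_I$ are rationals of $|\mathcal Z|^{O(1)}$ bits.

For both theorems it therefore suffices to integrate against $\operatorname{sign}f$ over $\mathbb B$, for one nonzero integer polynomial $f$, with $(sD)^{O(n)}$ extra bits of precision. From now on, $D$ stands for $(s+2)D$, and $\tau$ bounds the new bit lengths.

**Reduction to a rational integral.** For $y\in\mathbb R^n$, put $w=1+|y|^2$ and $\chi(y)=2y/w$. Up to null sets, $\chi$ maps each of $\{|y|<1\}$ and $\{|y|>1\}$ diffeomorphically onto $\mathbb B$. Its Jacobian is
$$\mathcal J=2^n(1-|y|^2)\,w^{-n-1}.$$
Let $\hat f=(1-|y|^2)\,w^D\,(f\circ\chi)$. This is a nonzero integer polynomial of degree at most $2D+2$. Since
$$\operatorname{sign}v=\frac1\pi\int_{\mathbb R}\frac{v\,du}{v^2+u^2}\qquad(v\ne0),$$
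every bounded measurable $h$ satisfies
$$\int_{\mathbb B}h\operatorname{sign}f\,dx=\frac1{2\pi}\int_{\mathbb R^{n+1}}(h\circ\chi)\,\frac{\mathcal J\hat f}{\hat f^2+u^2}\,dy\,du.\tag{9}$$
The integral converges absolutely, because the measure
$$d\lambda=\frac{|\mathcal J\hat f|}{\hat f^2+u^2}\,dy\,du$$
has total mass $2\pi\operatorname{vol}\mathbb B=O(1)$.

Take $h=Q$, and put
$$G=w^{D+1}(\hat f^2+u^2),\qquad k=n+1,\qquad\nu=n+2.$$
The integrand on the right of (9) is $N/G^k$, where $N$ is an integer polynomial of degree $O(nD)$. Choose an even $m=O(D)$ with $m\ge\deg G$ and $km-\nu\ge\deg N$. Homogenize $G$ and $N$ to forms $F\ge0$ and $A$ of degrees $m$ and $km-\nu$.

The function $A/F^k$ is even and homogeneous of degree $-\nu$. Central projection gives
$$\int_{\mathbb B}Q\operatorname{sign}f\,dx=\frac1{4\pi}\int_{\mathbb S}AF^{-k}d\sigma.\tag{10}$$
Theorem 6 applies with $S=D^{O(n)}\tau$. This proves Theorem 1. ∎

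## 6. Proof of Theorem 2

Write "poly" for $D^{O(n)}(\tau p)^{O(1)}$. It suffices to achieve error $O(2^{-p})$.

**Isolating the oscillation.** Define the univariate profile
$$\rho(z)=\int_{\mathbb B}\frac{Q\operatorname{sign}f}{1+(z-\kappa P)^2}\,dx .$$
The Fourier transform of the Poisson kernel gives
$$\int_{\mathbb B}Qe^{i\kappa P}\operatorname{sign}f\,dx=\frac e\pi\int_{\mathbb R}e^{iz}\rho(z)\,dz.$$
On $\mathbb B$ we have $|Q|,|\kappa P|\le2^{\rm poly}$. So restricting to $|z|\le Z$, for a suitable power of two $Z=2^{\rm poly}$, causes an error of at most $2^{-p}$.

Let $\kappa_2$ be the denominator of $\kappa$. Repeat the derivation of (10) with
$$G_z=G\cdot\kappa_2^2\,w^{2D}\big(1+(z-\kappa P\circ\chi)^2\big)\in\mathbb Z[z,y,u].$$
This gives $4\pi\rho(z)=\int_{\mathbb S}A_zF_z^{-k}d\sigma$, again with $m=O(D)$. For real $z$ we have $F_z\ge0$ and $G_z\ge\hat f^2$.

**Making the family smooth.** For $\delta>0$, define
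$$4\pi\rho_\delta(z)=\int_{\mathbb S}A_z(F_z+\delta\Phi)^{-k}d\sigma.$$
In affine coordinates, this multiplies the integrand by $(1+\delta\Phi(1,y,u)/G_z)^{-k}$. Hence, for real $z$, we have $|\rho_\delta(z)|\le2^{\rm poly}$ and
$$|\rho(z)-\rho_\delta(z)|\le\sup_{\mathbb B}|Q|\int\min\big(1,\ k\delta\,\Phi(1,y,u)/\hat f^2\big)\,d\lambda.\tag{11}$$

Let $R\ge2$, $d=2D+2$ and $\eta=(2R)^{-n}/d$. We discard three sets.

1. The set $|y|>R$ has $\lambda$-measure $O(1/R)$, because $\chi$ maps it injectively into the ball of radius $2/R$.
2. The set where $|y|\le R$ and $|u|>R\max_{|y|\le R}|\hat f|$ has measure $O(1/R)$, by integration in $u$.
3. The set where $|y|\le R$ and $|\hat f|<\eta^d$ has measure at most $\pi2^n/R$.

For the third bound, note that a monic univariate polynomial of degree $j$ has modulus at least $\eta^j$ outside a real set of length $2j\eta$. Apply this in the last variable, then to the leading coefficient in the preceding variable, and so on. The degrees sum to at most $d$, and the final coefficient is a nonzero integer. So the exceptional $y\in[-R,R]^n$ have volume at most $2d\eta(2R)^{n-1}=1/R$. Now use $|\mathcal J|\le2^n$.

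Off these three sets, $\Phi(1,y,u)/\hat f^2\le(2R)^{\rm poly}$. Choose first $R=2^{\rm poly}$ and then a power of two $\delta=2^{-\rm poly}$. This makes (11) at most $2^{-p}/Z$, and the bound persists for smaller $\delta$.

The discriminant of $F_1+\delta\Phi$ is a nonzero polynomial in $\delta$ of degree $\nu(m-1)^{\nu-1}$. After halving $\delta$ at most that many times, $F_1+\delta\Phi$ is smooth. Smoothness is tested by a rank computation, using (G1).

**Integrating the profile.** Apply Lemma 4 to the family $\delta^{-1}F_z+\Phi$ and the numerator $\delta^{-k}A_z$, with $S=\rm poly$. Subdivide $[-Z,Z]$ as in Section 3. Take $L=\rm poly$ so large that the residual pieces contribute at most $2^{-p}$. The number of good pieces is poly.

On a good piece $[z_0,z_0+\ell]$,
$$4\pi\rho_\delta(z)=\frac{a(z)^{\mathsf T}T(z,z_0)}{\Delta(z)}\,y(z_0),\qquad y_j(z_0)=\int_{\mathbb S}\frac{b_j\,d\sigma}{(\delta^{-1}F_{z_0}+\Phi)^{k_j}}.$$
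Since $\Phi\ge\nu^{1-m/2}$ on $\mathbb S$, these integrands are bounded by $2^{\rm poly}$. After clearing denominators, Theorem 6 computes $y(z_0)$ to poly bits in poly time.

By (5), the row vector $a^{\mathsf T}T/\Delta$ is holomorphic and bounded by $2^{\rm poly}$ on $|z-z_0|\le2\ell$. Its Taylor coefficients are rational and can be computed exactly from (2). We thus obtain a rational polynomial $q$, of degree and bit length poly, that is within $2^{-p}/Z$ of $\rho_\delta$ on the piece.

The function $e^{iz}q(z)$ has the antiderivative
$$-ie^{iz}\sum_ji^jq^{(j)}(z).$$
It remains to evaluate $e^{iz}$ at the endpoints to poly bits. Evaluate $e^{iz/Z}$ by its Taylor series and square $\log_2Z$ times, losing $O(\log Z)$ bits. Summing over the good pieces proves Theorem 2. ∎

## 7. Proof of Corollary 3

We may take $K$ to be an integer. Truncate and round the Chebyshev expansions of $a$ and $\phi$. This gives polynomials with dyadic coefficients, of degree and bit length $O(\log(K/\varepsilon))$, whose use changes $u$ by at most $\varepsilon$.

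Put $l'=l+1$ and rescale the parameter box to $[0,1/2]^{l'}$. Extend $u$ to $[0,1]^{l'}$ by clamping the coordinates. The result is $O(K)$-Lipschitz. Choose $b=O(\log(K/\varepsilon))$ with $K2^{-b}\le\varepsilon$ and $2^b>4l'+2$.

By Theorem 2, a Boolean circuit of size $b^{O(1)}$ computes $u$ within $O(\varepsilon)$ at any point with $b$-bit coordinates. A ReLU network with bounded weights simulates this circuit, and converts its output to real numbers, with size $b^{O(1)}$.

The bits of a coordinate $v$ are extracted by iterating $v\mapsto2v-1_{v\ge1/2}$. Replace the step function by a ramp of width $2^{-2b}$, which takes $O(b)$ neurons with bounded weights. The first $b$ bits are then correct unless $v$ is within $2^{-2b}$ of $2^{-b}\mathbb Z$.

To remove this exceptional set, we use a median of shifted copies, as in [19]. Evaluate the network at the $2l'+1$ points
$$v+\frac{j\,2^{-b}}{2l'+1}(1,\dots,1),\qquad0\le j\le2l'.$$
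Each coordinate is exceptional for at most one $j$. So a majority of the outputs are within $O(\varepsilon)$ of $u(v)$. The medians of their real and imaginary parts are computed by a fixed ReLU network and have error $O(\varepsilon)$. Rescaling $\varepsilon$ finishes the proof. ∎

## References

1. S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.
2. S. Basu, M.-F. Roy, Bounding the radii of balls meeting every connected component of semi-algebraic sets, *J. Symbolic Comput.* 45 (2010).
3. M. Ben-Or, D. Kozen, J. Reif, The complexity of elementary algebra and geometry, *J. Comput. System Sci.* 32 (1986).
4. A. Bostan, P. Lairez, B. Salvy, Creative telescoping for rational functions using the Griffiths–Dwork method, ISSAC 2013.
5. J. Carlson, P. Griffiths, Infinitesimal variations of Hodge structure and the global Torelli problem, *Journées de géométrie algébrique d'Angers*, 1980.
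6. D. V. Chudnovsky, G. V. Chudnovsky, Computer algebra in the service of mathematical physics and number theory, *Computers in Mathematics*, Dekker, 1990.
7. C. Sabbah, C. Schnell, Degenerating complex variations of Hodge structure in dimension one, arXiv:2206.08166.
8. P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
9. V. Domínguez, I. Graham, T. Kim, Filon–Clenshaw–Curtis rules for highly oscillatory integrals with algebraic singularities and stationary points, arXiv:1207.2283.
10. A. Gibbs, D. Hewett, D. Huybrechs, Numerical evaluation of oscillatory integrals via automated steepest descent contour deformation, arXiv:2307.07261.
11. P. Griffiths, On the periods of certain rational integrals I, II, *Ann. of Math.* 90 (1969).
12. D. Harvey, J. van der Hoeven, Integer multiplication in time $O(n\log n)$, *Ann. of Math.* 193 (2021).
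13. F. Henríquez, C. Schwab, Deep ReLU neural network emulation in high-frequency acoustic scattering, arXiv:2405.12624.
14. D. Henrion, J.-B. Lasserre, C. Savorgnan, Approximate volume and integration for basic semialgebraic sets, *SIAM Rev.* 51 (2009).
15. P. Griffiths, J. Harris, *Principles of Algebraic Geometry*, Wiley, 1978. (Background for Section 3: harmonic theory, Ch. 0; the transformation law for residues, Ch. 5.)
16. D. Huybrechs, A. Kuijlaars, N. Lejon, A numerical method for oscillatory integrals with coalescing saddle points, arXiv:1806.06549.
17. P. Koiran, Approximating the volume of definable sets, FOCS 1995.
18. P. Lairez, M. Mezzarobba, M. Safey El Din, Computing the volume of compact semi-algebraic sets, ISSAC 2019, arXiv:1904.11705.
19. J. Lu, Z. Shen, H. Yang, S. Zhang, Deep network approximation for smooth functions, *SIAM J. Math. Anal.* 53 (2021).
20. L. Ramesh, N. Weiss, Exact volumes of semi-algebraic convex bodies, arXiv:2602.04707.
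21. C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge, 2003.
22. M. Dyer, A. Frieze, On the complexity of computing the volume of a polyhedron, *SIAM J. Comput.* 17 (1988).
23. Asymptotic evaluation of multidimensional oscillatory integrals, arXiv:2610.22767.
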